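\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Var}{Var}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\def\PP{\mathbb{P}}
\def\XX{\mathbb{X}}
\def\A{\mathcal{A}}
\def\B{\mathcal{B}}
\def\G{\mathcal{G}}
\def\KL{\mathcal{K}}
\def\LL{\mathcal{L}}
\def\Q{\mathcal{Q}}
\def\Sc{\mathcal{S}}
\def\Z{\mathcal{Z}}

\begin{document}
\title[The exponential law for all rare events]{The exponential law for all rare events over hyperbolic groups and symmetric spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in a Bernoulli shift over a non-elementary hyperbolic group, the hitting time of every rare event obeys an exponential law. The event is an arbitrary measurable set $A$, time is measured by the volume of the explored ball, and the error is a power of $\mu(A)$. We identify the normalizing constant and show that it is bounded away from zero. No such statement is true over $\ZZ$. An analogous theorem holds on every symmetric space of non-compact type: the distance function to any sparse equivariant factor of a Poisson process converges to the function that defines the ideal Poisson--Voronoi tessellation.

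The proof has two ingredients. The first is a Poisson approximation in which the only input about the event is its entropy. The second is a decomposition of large balls into thin sectors that are almost preserved by each right translation.
\end{abstract}

\maketitle

\section{Introduction}

The waiting time for a rare event in a sufficiently random system is expected to be exponential. Theorems of this kind make two assumptions, one on the system and one on the event. Abadi and Saussol \cite{as} reduced the first to $\alpha$-mixing with no rate. Their events are cylinders, or unions of $n$-cylinders that are unlikely to occur before time $n$. Results for $\ZZ^d$ and other amenable groups \cite{acrv,yoa} also restrict the event, through its shape or through the mixing properties of its translates.

Over $\ZZ$ some restriction on the event is unavoidable, even for independent trials. The hitting time of the base of a Rokhlin tower is almost uniform. Lacroix \cite{lac} and Kupsa and Lacroix \cite{kl} showed that in any aperiodic ergodic system, every limit law compatible with stationarity occurs for some sequence of events.

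Our main result is that the restriction disappears when the acting group is negatively curved. For a Bernoulli shift over a free group, or over any non-elementary hyperbolic group, the volume of the smallest ball containing a visit to $A$ is approximately exponential, up to the rounding imposed by integer radii. We point out three features.\\
a) The result holds for \emph{every} measurable set, with an error that depends only on its measure. Hence it holds for all factors of i.i.d.\ fields, with no assumption on the coding.\\
b) As in Galves and Schmitt \cite{gs}, the parameter has the form $\lambda(A)\mu(A)$. We give a formula for $\lambda(A)$. In contrast with \cite{as}, it cannot be small.\\
c) There is a continuous version on all symmetric spaces of non-compact type, of any rank. For Poisson processes of vanishing intensity the limiting object is the ideal Poisson--Voronoi tessellation \cite{dcelu,fmw}. We show that every sparse factor of a Poisson process has the same limiting distance function.

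The closest earlier work concerns factors of i.i.d. Cs\'oka, Harangi and Vir\'ag \cite{chv} obtained entropy inequalities by revealing the coordinates in a random order and recording the information that each one brings. We borrow this device. Fr\k{a}czyk \cite{fra} proved that sparse factors over exact groups are approximately hyperfinite, answering a question in \cite{cmp}. That result describes a sparse set near one of its own points. A hitting time depends on how the set looks from a typical point of the group, at a distance of order $\log(1/\mu(A))$. To our knowledge no limit law for general factors was known at this scale.

The first of our two ingredients is geometric. The group can be cut into thin sectors so that, for each fixed $w$, most elements $u$ of a large ball lie in the same sector as $uw$. Consequently the information about a visit at $u$ comes mostly from coordinates in the sector of $u$, however distant the coordinates defining $A$ may be.

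The second is a pair of martingale inequalities, valid on any countable group. They turn this localization of information into approximate independence of the sectors and into a bound on clustering. They replace the mixing assumption of the classical proofs.

\section{Statement of the results}

Let $\Gamma$ be a countable group with a left-invariant metric $d$ whose balls are finite. We write $|u|=d(e,u)$, $B_r=\{u\colon |u|\le r\}$ and $V(r)=\#B_r$. Let $\A$ be a standard probability space and let $\mu$ be the product measure on $\Sigma=\A^\Gamma$. The shifts are $(T^ux)_g=x_{ug}$, so that $T^sT^u=T^{us}$. The hitting time of a measurable set $A\subset\Sigma$ is
\[
\tau_A(x)=\inf\{|u|\colon T^ux\in A\}.
\]

\begin{theorem}\label{thm:hyp}
Let $\Gamma$ be a non-elementary hyperbolic group with a word metric. There are an integer $q\ge1$ and constants $c,C>0$, depending only on $(\Gamma,d)$, with the following property. For every measurable $A\subset\Sigma$ with $\mu(A)>0$ there are numbers $\lambda_m(A)$, depending on $m$ only modulo $q$, such that:
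\begin{itemize}
\item the hitting time satisfies
\[
\sup_{m=0,1,2,\dots}\left|\mu(\tau_A>m)-e^{-\lambda_m(A)\mu(A)V(m)}\right|\le C\mu(A)^c;
\]
\item we have $c\le\lambda_m(A)\le1$;
\item the constant differs from $1$ only because of short returns:
\[
1-\lambda_m(A)\le\mu\Big(T^sx\in A\text{ for some }0<|s|\le\log\tfrac1{\mu(A)}\ \Big|\ A\Big).
\]
\end{itemize}
For a free group with a free basis one can take $q=1$.
\end{theorem}

The period $q$ comes from the automaton that generates the spheres of $\Gamma$. The constant $\lambda_m(A)$ is the mean reciprocal size of a cluster of visits; see \eqref{eq:lambda}.

We turn to the continuous setting. Let $\XX$ be a symmetric space of non-compact type, for instance a hyperbolic space. Let $G$ be the identity component of its isometry group and $K$ the stabilizer of a point $o$. Fix a Cartan subspace $\mathfrak a$ with closed positive chamber $\mathfrak a^+$, and let $M$ be its centralizer in $K$. Let $2\rho$ be the sum of the positive roots with multiplicities, $\hat\rho\in\mathfrak a^+$ the unit vector dual to it, and $h=2\rho(\hat\rho)$ the volume growth exponent. To $\xi=kM\in\B:=K/M$ we attach the Busemann function
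\[
b_\xi(z)=\lim_{t\to\infty}\big(d(z,ke^{t\hat\rho}o)-t\big).
\]
We identify $(\xi,t)\in\B\times\RR$ with the function $b_\xi+t$. These functions form a single $G$-orbit. It carries the invariant measure $\nu=\sigma(d\xi)\,he^{ht}dt$, where $\sigma$ is the $K$-invariant probability on $\B$ (see \cite{fmw}).

Consider a Poisson process on $G$ with Haar intensity, possibly with independent marks. A \emph{Poisson factor} is an almost surely non-empty random closed subset of $\XX$ that is a measurable $G$-equivariant function of this process. This includes equivariant functions of Poisson processes on $\XX$.

\begin{theorem}\label{thm:sym}
Let $\Pi_n$ be any Poisson factors such that $d(o,\Pi_n)\to\infty$ in probability. There are numbers $r_n$ such that:
\begin{itemize}
\item the ratio $\vol B(o,d(o,\Pi_n))/\vol B(o,r_n)$ converges in distribution to the exponential law of mean one;
\item for the topology of locally uniform convergence, $d(\cdot,\Pi_n)-r_n$ converges in distribution to $\min_i(b_{\xi_i}+t_i)$, where $\{(\xi_i,t_i)\}$ is a Poisson process of intensity $\nu$.
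\end{itemize}
\end{theorem}

The regions where a given index attains the minimum are the cells of the ideal Poisson--Voronoi tessellation. The theorem concerns the distance function and not the individual Voronoi cells, since several points of one cluster may give the same Busemann function.

In both theorems the randomness is produced from independent noise. This assumption cannot be replaced by a spectral one.

\begin{example}
Let $\Pi_n$ be the $PSL_2(\ZZ)$-orbit of the horoball $\{\operatorname{Im}z\ge n\}$ in the hyperbolic plane, moved by a uniform element of $PSL_2(\RR)/PSL_2(\ZZ)$. The action on this quotient is mixing and tempered, like the Poisson action. However, $d(o,\Pi_n)-\log n$ converges to a variable bounded above by $\log(2/\sqrt3)$, so the exponential law fails.
\end{example}

Bowen, Michelen and Perkins \cite{bmp} showed that certain lattice packings of the hyperbolic plane are not weak Poisson factors. Theorem~\ref{thm:sym} has a consequence of the same kind on every $\XX$.

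\begin{example}
Suppose that the open balls of radius $R_n\to\infty$ around the points of a Poisson factor $\Pi_n$ are disjoint. Then the density $\PP(d(o,\Pi_n)<R_n)$ of this packing tends to zero.
\end{example}

\begin{proof}
If the density tends to $\delta>0$ along a subsequence, then by \eqref{eq:vol} below $\PP(d(o,\Pi_n)<R_n-s)\to\delta e^{-hs}$ for all $s\ge0$. By Theorem~\ref{thm:sym} this limit must equal $1-\exp(-e^{h(t-s)})$ for some $t$, which is impossible.
\end{proof}

The next section contains the geometric property on which both theorems rest. The letters $c,C$ denote positive constants that may change from line to line.

\section{Large balls split into sectors}

Given a partition $\Sc$ of $\Gamma$, let $\Sc(g)$ be the class of $g$. The \emph{leak} of a random partition $\Sc$ on a finite set $F$ is
\[
\kappa=\sup_{w\in\Gamma}\ \sum_{u\in F}\PP\big(\Sc(u)\ne\Sc(uw)\big).
\]
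We say that $(\Gamma,d)$ \emph{has sectors} if $V(r)=e^{hr+o(r)}$ for some $h>0$ and the following holds. For every $\epsilon\in(0,1)$ there is $c(\epsilon)>0$ such that, for all large $r$, some random partition $\Sc$ of $\Gamma$ satisfies
\[
\diam(S\cap B_r)\le\epsilon r\quad\text{for all }S\in\Sc,
\]
and has leak at most $e^{-c(\epsilon)r}V(r)$ on $B_r$. We call $\Sc$ a partition into $\epsilon$-sectors.

\begin{example}
In a free group of rank at least two, put two reduced words in the same class if they share a prefix of length $r-\ell$. Shorter words are singletons. The traces on $B_r$ have diameter at most $2\ell$. A word $u$ with $|u|\ge r-\ell$ leaves its class only if $w$ cancels its last $|u|-r+\ell+1$ letters. So the leak is at most $(\ell+2)V(r-\ell)$.
\end{example}

The point is that the bound is uniform in $w$. In $\ZZ$, a long translation moves every point out of its interval.

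\begin{proposition}\label{pro:sectors}
The following groups have sectors:
\begin{itemize}
\item[(i)] a non-elementary hyperbolic group with a word metric;
\item[(ii)] a torsion-free cocompact lattice in $G$, with the metric $d(u,v)=d(uo,vo)$.
\end{itemize}
\end{proposition}

We use the random partition of Calinescu, Karloff and Rabani \cite{ckr}.

\begin{lemma}\label{lem:ckr}
Let $D$ be a pseudo-metric on a countable set covered by $N$ balls of radius $1$. There is a random partition into sets of diameter at most $4$ that separates any two points $u,v$ with probability at most $(1+\log N)D(u,v)$.
\end{lemma}

\begin{proof}
Order the centres at random and choose $R$ uniformly in $[1,2]$. Assign each point to the first centre within distance $R$. Given $u,v$, call the centres $z_1,\dots,z_N$ by increasing distance to $\{u,v\}$. If $u$ and $v$ are separated, then for some $j$ the radius $R$ lies between $D(z_j,u)$ and $D(z_j,v)$, and $z_j$ precedes $z_1,\dots,z_{j-1}$. This has probability at most $D(u,v)/j$.
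\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:sectors}(i)]
Let $(u|v)=\frac12(|u|+|v|-d(u,v))$. Hyperbolicity means that $(u|v)\ge\min\{(u|w),(w|v)\}-\delta$. By Coornaert's theorem \cite{coo}, $V(r)/e^{hr}$ is bounded above and below for some $h>0$. We claim that for all $w$ and all $0\le t\le r$,
\begin{equation}\label{eq:cancel}
\#\{u\in B_r\colon (u|uw)<r-2t\}\le Ce^{-ht}V(r).
\end{equation}
Since $(u|uw)=|u|-(u^{-1}|w)$, such a $u$ satisfies $|u|<r-t$ or $(u^{-1}|w)>t$. In the second case, let $w'$ be the point at distance $\lfloor t\rfloor$ from $e$ on a geodesic to $w$. Then $(u^{-1}|w')\ge\lfloor t\rfloor-\delta$, so $d(u^{-1},w')\le r-\lfloor t\rfloor+2\delta$. This proves \eqref{eq:cancel}.

Let $n=\lfloor(1-\epsilon/3)r\rfloor$ and take $a>0$ with $e^{a\delta}\le2$. Frink's metrization lemma \cite{fri} gives a metric $D$ on $\Gamma$ with
\[
\tfrac14e^{a(n-(u|v))}\le D(u,v)\le e^{a(n-(u|v))}\qquad(u\ne v).
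\]
The unit $D$-balls centred in $B_n$ cover $\Gamma$. Apply Lemma~\ref{lem:ckr}. Distinct $u,v\in B_r$ in the same class satisfy $(u|v)\ge n-C$, hence $d(u,v)\le\epsilon r$ for large $r$. By \eqref{eq:cancel} with $t=\epsilon r/12$, all but an exponentially small fraction of the $u\in B_r$ satisfy $D(u,uw)\le e^{-a\epsilon r/6}$. Since $\log V(n)=O(r)$, the bound on the leak follows.
\end{proof}

For (ii) we recall some standard facts. We identify $G$ with its adjoint group and write $\|g\|$ for the operator norm. Fix a measurable Cartan decomposition $g=k_ge^{a(g)}k'_g$ with $a(g)\in\mathfrak a^+$, and put $a(go)=a(g)$. Then $|a(g)|$ is comparable to $\log\|g\|$, and
\[
|a(g_1gg_2)-a(g)|\le|a(g_1)|+|a(g_2)|.
\]
In these coordinates Haar measure is uniform in $k$ and $k'$, with density proportional to $\prod_{\alpha>0}\sinh^{m_\alpha}\alpha(a)$ in $a$. The vector $\hat\rho$ is regular and is the unique maximizer of $2\rho$ on the unit ball. Laplace's method gives
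\begin{equation}\label{eq:vol}
\vol B(o,r)\sim Cr^{(\dim\mathfrak a-1)/2}e^{hr}.
\end{equation}
Moreover, for each $\eta>0$ there is $c>0$ such that for large $r$,
\begin{equation}\label{eq:regular}
\vol\{z\in B(o,r)\colon|a(z)-r\hat\rho|>\eta r\}\le e^{(h-c)r}.
\end{equation}

Let $\mathfrak n$ and $\mathfrak n^-$ be the sums of the positive and of the negative root spaces. Put $N^-=\exp\mathfrak n^-$ and $P=M\exp\mathfrak a\exp\mathfrak n$. Almost every $k\in K$ can be written $k=np$ with $n\in N^-$ and $p\in P$. This is a block triangular factorization, so the entries of $n$ are rational functions of those of $k$. By \L ojasiewicz's inequality, a non-zero analytic function on $K$ is smaller than $s$ in modulus on a set of measure $O(s^c)$. Hence $\|n\|,\|p\|\le t$ outside a subset of $K$ of measure at most $Ct^{-c}$.

\begin{proof}[Proof of Proposition~\ref{pro:sectors}(ii)]
Put $\ell=\epsilon r/4$, $a_0=(r-\ell)\hat\rho$ and
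\[
D_0(g,g')=d(k_ge^{a_0}o,\,k_{g'}e^{a_0}o).
\]
Let $0<\eta\le\epsilon/8$ and fix $w\in G$. Call $g$ \emph{regular} if $|a(g)-r\hat\rho|\le\eta r$. Call it \emph{transverse} if $k'_gk_w=np$ with $\|n\|,\|p\|\le e^{\eta r}$.

Let $\alpha_0=\min_{\alpha>0}\alpha(\hat\rho)$. We call a quantity \emph{small} if it is at most $e^{C\eta r-\alpha_0\ell}$, with $C$ depending only on $\XX$. We choose $\eta$ so that the small quantities below decay exponentially in $r$.

\emph{Claim: if $g$ is regular and transverse, then $D_0(g,gw)$ is small.}

Write $a=a(g)$, $b=a(w)$ and $y=a+b$. For every positive root $\alpha$,
\begin{equation}\label{eq:roots}
\alpha(y)\ge\alpha(y-a_0)\ge\alpha(a-a_0)\ge\alpha_0\ell-C\eta r.
\end{equation}
We have
\[
gw=k_g\,n'\,e^y\,p'\,k'_w,\qquad n'=e^ane^{-a},\quad p'=e^{-b}pe^b.
\]
Conjugation by $e^{-b}$ expands no block of an element of $P$, so $\|p'\|\le Ce^{\eta r}$. The logarithm is polynomial on unipotent matrices, so $|\log n|\le e^{C\eta r}$. By \eqref{eq:roots}, both $n'$ and $n''=e^{-a_0}n'e^{a_0}$ are at a small distance from the identity. In particular $|a(gw)-y|\le C\eta r$.

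Set $\zeta=k_{gw}^{-1}k_gn'$. Then
\begin{equation}\label{eq:zeta}
\|e^{-y}\zeta e^y\|=\big\|e^{a(gw)-y}\,k'_{gw}\,(p'k'_w)^{-1}\big\|\le e^{C\eta r}.
\end{equation}
So the block of $\zeta$ from a root space $\mathfrak g_\beta$ to a root space $\mathfrak g_{\beta'}$ has norm at most $e^{C\eta r+\beta'(y)-\beta(y)}$. This is small when $\beta>0\ge\beta'$. Thus $k_{gw}^{-1}k_g$ moves the subspace $\mathfrak n$ by a small amount. The stabilizer of $\mathfrak n$ in $K$ is $M$, and $K/M$ embeds in the Grassmannian. Therefore
\[
\zeta=\exp(Z)\exp(Z')\,m,
\]
with $m\in M$ and with small $Z\in\mathfrak n^-$ and $Z'\in\operatorname{Lie}P$.

Neither $\Ad(e^{-y})$ nor $\Ad(e^{-a_0})$ expands $Z'$, and $m$ commutes with $\exp\mathfrak a$. Taking a logarithm in \eqref{eq:zeta} therefore gives $|\Ad(e^{-y})Z|\le e^{C\eta r}$. By \eqref{eq:roots},
\[
\Ad(e^{-a_0})Z=\Ad(e^{y-a_0})\Ad(e^{-y})Z
\]
is small. It follows that $e^{-a_0}k_{gw}^{-1}k_ge^{a_0}=(e^{-a_0}\zeta e^{a_0})(n'')^{-1}$ is at a small distance from $m$. Since $m$ fixes $o$, the claim is proved.

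We now pass to the lattice, for which $V(r)$ is comparable to $\vol B(o,r)$. Take a bounded neighbourhood $O$ of the identity in $G$ whose translates $Ou$, $u\in\Gamma$, are disjoint. Let $\gamma$ be uniform in $O$. For a Borel set $E\subset G$, the expected number of $u\in B_r$ with $\gamma u\in E$ is at most $C$ times the Haar measure of $\{g\in E\colon d(o,go)\le r+C\}$. By the estimates recalled above, the expected fraction of $u\in B_r$ for which $\gamma u$ is irregular or not transverse is exponentially small, uniformly in $w$.

Apply Lemma~\ref{lem:ckr} to $D(u,v)=D_0(\gamma u,\gamma v)$, for which $\log N=O(r)$. Then make a singleton of each $u\in B_r$ with $\gamma u$ irregular. This adds to the leak at most twice the expected number of such $u$. By the claim, the leak is at most $e^{-cr}V(r)$. The traces on $B_r$ have diameter at most $2(\ell+\eta r)+4\le\epsilon r$.
\end{proof}

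\section{Proof of the main theorem}

Both theorems will be deduced from the following estimate. We write $H(Y)$ for the Shannon entropy of a finite-valued variable $Y$.

\begin{theorem}\label{thm:void}
Suppose that $(\Gamma,d)$ has sectors. For every small enough $\epsilon>0$ there is $c>0$ such that the following holds for all large $r$. Let $Y$ be a finite-valued variable on $\Sigma$ and let $A\in\sigma(Y)$, with
\[
\mu(A)\le\tfrac12,\qquad H(Y)V(r)\le e^{cr}.
\]
For $u\in B_r$ let $A_u\subset A$ belong to $\sigma(Y)$, and put $X_u=1_{A_u}\circ T^u$. With the convention $0/0=0$, define
\[
\Lambda=\sum_{u\in B_r}\EE\,\frac{X_u}{\sum_{v\in B_r,\ d(u,v)\le\epsilon r}X_v}.
\]
Then
\[
\big|\mu(X_u=0\text{ for all }u\in B_r)-e^{-\Lambda}\big|\le e^{-cr}.
\]
If moreover $A_u=A$ for all $u$ and $\mu(A)V(r)\ge1$, then $\Lambda\ge e^{-o(r)}\mu(A)V(r)$, uniformly in $A$.
\end{theorem}

The quantity $\Lambda$ counts clusters, in the manner of Aldous's harmonic mean formula \cite{ald}.

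We first set up the random revealing of \cite{chv}. Let $(U_g)_{g\in\Gamma}$ be independent uniform labels in $[0,1]$, independent of $x$. Let $\G_g^-$ be generated by all the labels and by the coordinates $x_{g'}$ with $U_{g'}<U_g$. Let $\G_g^+$ be generated by $\G_g^-$ and $x_g$. For a variable $N$ on $\Sigma$, write $N_g^\pm=\EE[N|\G_g^\pm]$. If $N$ is a bounded vector depending on finitely many coordinates and $\Phi$ is continuous, a telescoping sum gives
\begin{equation}\label{eq:tel}
\EE\Phi(N)-\Phi(\EE N)=\sum_g\EE\big[\Phi(N_g^+)-\Phi(N_g^-)\big].
\end{equation}

For a finite-valued $Y$ depending on finitely many coordinates, put
\[
i_Y(g)=H(Y|\G_g^-)-H(Y|\G_g^+).
\]
This is the mutual information of $Y$ and $x_g$ given $\G_g^-$. By telescoping, invariance and data processing,
\begin{equation}\label{eq:info}
\sum_gi_Y(g)=H(Y),\qquad i_{Y\circ T^u}(g)=i_Y(u^{-1}g),\qquad 0\le i_{f(Y)}\le i_Y.
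\end{equation}
For a finite set $S$, let $I_S(g)=\sum_{u\in S}i_Y(u^{-1}g)$. If $\Sc$ has leak $\kappa$ on $F$, then
\begin{equation}\label{eq:leak}
\EE\sum_gI_{F\setminus\Sc(g)}(g)=\sum_wi_Y(w)\sum_{u\in F}\PP\big(u\notin\Sc(uw)\big)\le\kappa H(Y).
\end{equation}
Random partitions are always independent of $x$ and of the labels.

We shall also use the function
\[
\KL(a,b)=a\log\frac ab-a+b=\int_b^a\frac{a-t}t\,dt=\int_0^1\frac{(1-t)(a-b)^2}{b+t(a-b)}\,dt.
\]
It satisfies $\KL(a,b)\ge(\sqrt a-\sqrt b)^2$. It is subadditive, by the log-sum inequality. It does not increase when $a,b$ are replaced by $a\wedge1,b\wedge1$. Now
\[
i_Y(g)=\EE\sum_y\KL\big(\PP(Y=y|\G_g^+),\PP(Y=y|\G_g^-)\big).
\]
Hence, if $N=\sum_{u\in S}1_{E_u}$ with $E_u\in\sigma(Y\circ T^u)$, subadditivity gives
\begin{equation}\label{eq:key}
\EE\Big(\sqrt{N_g^+}-\sqrt{N_g^-}\Big)^2\le\EE\,\KL(N_g^+,N_g^-)\le I_S(g).
\end{equation}

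In the next two lemmas $\Gamma$ is any countable group. Both sides of each inequality are continuous when $Y$ is approximated in probability by variables with the same finite range. In the proofs we may therefore assume that $Y$ depends on finitely many coordinates.

The first lemma has the shape of the Chen--Stein bound \cite{agg}, with an entropy in place of the mixing term.

\begin{lemma}\label{lem:indep}
Let $F$ be finite, let $Y$ be finite-valued, and let $E_u\in\sigma(Y\circ T^u)$ for $u\in F$. Let $\Sc$ have leak $\kappa$ on $F$. Put $N_S=\sum_{u\in F\cap S}1_{E_u}$ and $N=\sum_SN_S$. Then
\begin{multline*}
\big|\mu(N=0)-e^{-\EE N}\big|\le\EE_\Sc\sum_{S\in\Sc}\big[(\EE N_S)^2+\EE(N_S-1)_+\big]\\
+3\kappa H(Y)+3\sqrt{\kappa H(Y)\,\EE N},
\end{multline*}
where the inner expectations are taken for a fixed partition.
\end{lemma}

\begin{proof}
Fix the partition and let $J=\sum_gI_{F\setminus\Sc(g)}(g)$. Put $\Phi(m)=\prod_S(1-m_S)$. We apply \eqref{eq:tel} to $\Phi((N_S\wedge1)_S)=1_{\{N=0\}}$. The initial value $\prod_S(1-1\wedge\EE N_S)$ differs from $e^{-\EE N}$ by at most $\sum_S(\EE N_S)^2$.

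For a given $g$, write $m_S^\pm=1\wedge(N_S)_g^\pm$, and let $\Delta$ denote the increment from $-$ to $+$. Put $S_0=\Sc(g)$ and $R(m)=\prod_{S\ne S_0}(1-m_S)$. Then
\begin{equation}\label{eq:three}
\begin{split}
\Delta\Phi={}&\nabla\Phi(m^-)\cdot\Delta m\\
&+(1-m_{S_0}^-)\big[\Delta R-\nabla R(m^-)\cdot\Delta m\big]-\Delta m_{S_0}\,\Delta R.
\end{split}
\end{equation}
Let $\KL_g=\sum_{S\ne S_0}\KL(m_S^+,m_S^-)$. By \eqref{eq:key} we have $\sum_g\EE\KL_g\le J$. We bound the contributions of the three terms of \eqref{eq:three}, summed over $g$.

By concavity, $\EE[\Delta m_S|\G_g^-]\le0$. Also $|\partial_S\Phi|\le1$. So the first term contributes, in absolute value, at most
\[
-\sum_S\sum_g\EE\Delta m_S=\sum_S\big[1\wedge\EE N_S-\EE(1\wedge N_S)\big]\le\sum_S\EE(N_S-1)_+.
\]

For the second term, let $m^t=m^-+t\Delta m$ and $s_t=\sum_{S\ne S_0}m_S^t$. The pure second derivatives of $R$ vanish, and the mixed ones lie in $[0,e^{2-s_t}]$ at $m^t$. By Cauchy--Schwarz,
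\[
\Big|\frac{d^2}{dt^2}R(m^t)\Big|\le e^{2-s_t}\Big(\sum_{S\ne S_0}|\Delta m_S|\Big)^2\le s_te^{2-s_t}\sum_{S\ne S_0}\frac{(\Delta m_S)^2}{m_S^t}.
\]
Since $se^{2-s}\le e$, Taylor's formula bounds the bracket in \eqref{eq:three} by $e\KL_g$. The second term contributes at most $eJ$.

For the third term, regard $R$ as a function of the variables $\sqrt{m_S}\in[0,1]$. With indices different from $S_0$, its squared gradient is
\[
4\sum_Sm_S\prod_{S'\ne S}(1-m_{S'})^2\le4.
\]
Hence $|\Delta R|\le2\sqrt{\KL_g}$. Next, the identity $(\Delta m_S)^2=\Delta(m_S^2)-2m_S^-\Delta m_S$ gives
\[
\sum_g\EE(\Delta m_S)^2\le\EE(1\wedge N_S)+2\big[1\wedge\EE N_S-\EE(1\wedge N_S)\big]\le2\EE N_S.
\]
By Cauchy--Schwarz the third term contributes at most $2\sqrt{2J\,\EE N}$.

It remains to average over the partition, using \eqref{eq:leak} and Jensen's inequality.
\end{proof}

The second lemma says that when a region is rarely visited, its visits fall into a single sector.

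\begin{lemma}\label{lem:cluster}
Let $p=\mu(A)$ and $Z_Q=\sum_{u\in Q}1_A\circ T^u$. Let $\Q$ be a fixed partition of a finite set $F$, and let $\Sc$ have leak $\kappa$ on $F$. Then
\[
\EE\sum_{Q\in\Q}\Big(Z_Q-\max_{S\in\Sc}Z_{Q\cap S}\Big)\le2\sum_{Q\in\Q}(p\,\#Q)^2+16H(1_A)\sqrt{\kappa\,\#F}.
\]
\end{lemma}

\begin{proof}
Give the sectors independent fair signs. This splits each $Q$ into $Q_+$ and $Q_-$. Let $\psi(a,b)=ab/(1+a+b)$. The average of $\psi(Z_{Q_+},Z_{Q_-})$ over the signs is
\begin{equation}\label{eq:signs}
\frac{Z_Q^2-\sum_SZ_{Q\cap S}^2}{4(1+Z_Q)}\ge\frac18\Big(Z_Q-\max_SZ_{Q\cap S}\Big).
\end{equation}

Now fix the sectors and the signs. The function $\psi$ is concave in each variable, and
\[
0\le\partial_a\partial_b\psi=\frac{1+a+b+2ab}{(1+a+b)^3}\le\frac1{2\sqrt{ab}}.
\]
Write $a^\pm=(Z_{Q_+})_g^\pm$ and $b^\pm=(Z_{Q_-})_g^\pm$. The increment of $\psi$ is the sum of $\psi(a^+,b^-)-\psi(a^-,b^-)$, of $\psi(a^-,b^+)-\psi(a^-,b^-)$, and of the integral of $\partial_a\partial_b\psi$ over a rectangle. The first two have non-positive mean by concavity. The third is at most
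\[
2\,\big|\sqrt{a^+}-\sqrt{a^-}\big|\,\big|\sqrt{b^+}-\sqrt{b^-}\big|.
\]
By \eqref{eq:tel} and \eqref{eq:key} with $Y=1_A$,
\[
\EE\psi(Z_{Q_+},Z_{Q_-})\le\tfrac14(p\,\#Q)^2+2\sum_g\sqrt{I_{Q_+}(g)I_{Q_-}(g)}.
\]
One of $Q_+,Q_-$ misses $\Sc(g)$, so $I_{Q_+}(g)I_{Q_-}(g)\le I_Q(g)I_{Q\setminus\Sc(g)}(g)$. Also $\sum_{Q,g}I_Q(g)=H(1_A)\#F$. We sum over $Q$, apply Cauchy--Schwarz in $(Q,g)$, and conclude with \eqref{eq:leak} and \eqref{eq:signs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:void}]
Let $c_1=c(1/4)$ and take $\epsilon\le c_1/(2h)$. Put $L=\epsilon r$, $p=\mu(A)$ and $W=e^{cr}$. Since $H(Y)\ge H(1_A)\ge p\log2$, we have $pV(r)\le2W$. Let $\Q$ and $\Sc$ be independent partitions into $\frac14$-sectors and into $\epsilon$-sectors. Below, $Q$ ranges over the traces of $\Q$ on $B_r$.

Fix any order on $B_r$. Call $u$ a \emph{leader} if $X_u=1$ and $X_v=0$ for every earlier $v$ with $d(u,v)\le L$. Let $E_u$ be this event and $N$ the number of leaders. Then $N=0$ if and only if all $X_u$ vanish. Moreover $E_u\in\sigma(Y'\circ T^u)$, where $Y'=(Y\circ T^s)_{s\in B_L}$ has entropy at most $V(L)H(Y)$.

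We apply Lemma~\ref{lem:indep} to $Y'$ and $\Q$. The entropy term satisfies
\[
\kappa H(Y')\le e^{-c_1r}V(L)W\le We^{-c_1r/2+o(r)},
\]
and $\EE N\le2W$. Since $\#Q\le V(r/4)$,
\[
\sum_Q(\EE N_Q)^2\le\sum_Q(p\,\#Q)^2\le p^2V(r)V(r/4)\le W^2e^{-3hr/4+o(r)}.
\]
Finally, a class of $\Sc$ contains at most one leader, and each leader is a visit to $A$. Therefore $(N_Q-1)_+\le Z_Q-\max_SZ_{Q\cap S}$. Lemma~\ref{lem:cluster} gives
\[
\sum_Q\EE(N_Q-1)_+\le W^2e^{-3hr/4+o(r)}+16We^{-c(\epsilon)r/2}.
\]
If $c$ is small enough, we obtain $|\mu(N=0)-e^{-\EE N}|\le e^{-cr}$ for every order. The average of $\EE N$ over all orders is $\Lambda$. So $\Lambda$ lies between two values of $\EE N$, and the first statement follows.

For the second statement, fix $\epsilon'>0$ and let $\Sc'$ be a partition into $\epsilon'$-sectors. Since $pV(r)\ge1$, we have $H(1_A)\le p\log(e/p)=O(rp)$. Also $pV(r/4)\to0$. Lemma~\ref{lem:cluster} then gives
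\[
\EE\sum_Q\max_{S\in\Sc'}Z_{Q\cap S}\ge\tfrac12pV(r)
\]
for large $r$. Each maximum is at most $V(\epsilon'r)$, so the expected number of visited sets $Q$ is at least $pV(r)/(2V(\epsilon'r))$. The first visit $u$ in such a set is a leader unless $\Q(us)\ne\Q(u)$ for some $s\in B_L$. Hence, for every order,
\[
\EE N\ge pV(r)\Big(\frac1{2V(\epsilon'r)}-V(L)e^{-c_1r}\Big).
\]
Since $\epsilon'$ is arbitrary, the result follows.
\end{proof}

\begin{remark}
The proof still works if the events $E_u$ are kept only for $u$ in a given subset of $B_r$. Keeping each $u$ independently with probability $\theta$ gives $\EE(1-\theta)^N=e^{-\theta\EE N}+O(e^{-cr})$. So the number of leaders is asymptotically Poisson whenever its mean stays bounded.
\end{remark}

To obtain the exponential law we must show that $\Lambda$ is proportional to the volume.

\begin{proof}[Proof of Theorem~\ref{thm:hyp}]
Let $p=\mu(A)$. We may assume that $p$ is small, since otherwise we can take $\lambda_m=1$ and enlarge $C$. We choose first a small $\epsilon>0$ and then a smaller $\eta\in(0,1)$, both depending only on $(\Gamma,d)$. Set
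\[
r=\frac{1+\eta}h\log\frac1p,\qquad L=\lfloor\epsilon r\rfloor.
\]
For small $\eta$, Theorem~\ref{thm:void} applies with $Y=1_A$. Given an integer $m\le r$, take $A_u=A$ for $u\in B_m$ and $A_u=\emptyset$ otherwise. We get
\begin{equation}\label{eq:first}
\big|\mu(\tau_A>m)-e^{-\lambda^{(m)}pV(m)}\big|\le e^{-cr},
\end{equation}
where
\begin{equation}\label{eq:lambda}
\lambda^{(m)}=\frac1{V(m)}\sum_{u\in B_m}\varphi(B_L\cap u^{-1}B_m),\qquad
\varphi(S)=\EE\Big[\frac1{\sum_{s\in S}1_A\circ T^s}\,\Big|\,A\Big].
\end{equation}
Clearly $\lambda^{(m)}\le1$, and $1-\lambda^{(m)}$ is at most the conditional probability of a return to $A$ within distance $L$. For $\epsilon\le h/2$ we have $L\le\log(1/p)$.

\emph{Step 1: periodicity.} We show that there are $q$ and $\gamma>0$, depending only on $(\Gamma,d)$, such that
\begin{equation}\label{eq:period}
|\lambda^{(m)}-\lambda^{(m')}|\le Ce^{-\gamma L}\quad\text{if }m,m'\ge3L\text{ and }m\equiv m'\bmod q.
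\end{equation}
Let $m-L\le|u|\le m$. Cut the shortlex word for $u$ as $u_1u_2$ with $|u_1|=m-2L$. For $s\in B_L$ we have $(u|us)\ge|u|-L\ge|u_1|$. By thin triangles, every geodesic from $e$ to $us$ passes within a fixed distance $R$ of $u_1$. Hence
\[
|us|-m=\min_{t\in B_R}\big(|u_1t|-|u_1|+|t^{-1}u_2s|\big)-2L.
\]
So $B_L\cap u^{-1}B_m$ is a function, independent of $m$, of $u_2$ and of the vector $(|u_1t|-|u_1|)_{t\in B_R}$.

Hyperbolic groups are shortlex automatic \cite{eps}. In particular, for fixed $t$ and $j$, the shortlex words $v$ with $|vt|-|v|=j$ form a regular language. So there is a finite deterministic automaton whose paths from the initial state spell the shortlex words, and whose state determines the vector above. We keep only the reachable states. Let $v_n$ count the words of length $n$ ending in each state.

By Coornaert's theorem the transition matrix has spectral radius $e^h$, and its $n$-th power is $O(e^{hn})$. Its eigenvalues of modulus $e^h$ are therefore semisimple, as observed in \cite{cf}. By the Perron--Frobenius theorem they are $e^h$ times roots of unity. Thus $e^{-hn}v_n$ is within $O(e^{-\gamma n})$ of a sequence of some period $q$, for some $\gamma\in(0,h]$. For a free group the state is the last letter, and $q=1$.

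The sum in \eqref{eq:lambda} equals $\langle v_{m-2L},f\rangle+O(V(m-L))$, where the vector $f$ does not depend on $m$ and has entries in $[0,V(2L)]$. After division by $e^{hm}$, it is within $O(e^{-\gamma L})$ of a $q$-periodic sequence for $m\ge3L$. The same holds for $V(m)$, by taking $\varphi=1$. This proves \eqref{eq:period}.

We define $\lambda_m(A)=\lambda^{(m')}$, where $m'\equiv m\bmod q$ and $3L\le m'<3L+q$.

\emph{Step 2: the lower bound.} Let $3L\le m<3L+q$, and let $H_m$ be the entropy of $(1_A\circ T^u)_{u\in B_m}$. We use the entropy inequality method of \cite{chv}. By \eqref{eq:cancel} there is a constant $t$ such that, for each $w$, at least half of the $u\in B_m$ satisfy $(u|uw)\ge m-2t$. For each $g$, the set of $u\in B_m$ with $(u|g)\ge m-2t$ has diameter at most $4t+2\delta$, hence bounded size. If $A$ depends on finitely many coordinates, \eqref{eq:info} gives
\[
H_m\ge\sum_g\max_{u\in B_m}i_{1_A}(u^{-1}g)\ge c\sum_g\sum_{\substack{u\in B_m\\(u|g)\ge m-2t}}i_{1_A}(u^{-1}g)\ge c_0V(m)H(1_A).
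\]
Here $c_0\in(0,1]$ depends only on $(\Gamma,d)$. The inequality between the two ends extends to all $A$ by approximation.

Let $P_m=\mu(\tau_A\le m)$, so that $p\le P_m\le pV(m)$. An event of probability $s$ has entropy at most $s\log(e/s)$. Conditioning on $\{\tau_A\le m\}$ therefore gives
\[
H_m\le P_m\log(e/p)+pV(m)\log(eV(m)).
\]
The random sum in the definition of $\Lambda$ is at least $1$ whenever there is a visit, so $P_m\le\lambda^{(m)}pV(m)$. Since $\log V(m)\le6\epsilon\log(1/p)+C$, we get
\[
\lambda^{(m)}\ge\frac{c_0\log(1/p)-\log(eV(m))}{\log(e/p)}\ge\frac{c_0}2
\]
for $\epsilon\le c_0/20$ and small $p$.

\emph{Step 3: conclusion.} For $3L\le m\le r$, replacing $\lambda^{(m)}$ by $\lambda_m(A)$ in \eqref{eq:first} costs at most
\[
Ce^{-\gamma L}pV(r)\le Cp^{\gamma\epsilon/h-\eta}.
\]
This is a positive power of $p$ for small $\eta$. For $m<3L$, both $\mu(\tau_A>m)$ and $e^{-\lambda_m(A)pV(m)}$ are within $pV(3L)\le Cp^{1-6\epsilon}$ of $1$. For $m\ge\lfloor r\rfloor$, Step~2 gives $e^{-\lambda_m(A)pV(m)}\le\exp(-cp^{-\eta})$. In that range $\mu(\tau_A>m)\le\mu(\tau_A>\lfloor r\rfloor)\le Cp^c$, by the case $m=\lfloor r\rfloor$ already treated.
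\end{proof}

\section{Symmetric spaces: universality of the ideal Poisson--Voronoi limit}

We apply Theorem~\ref{thm:void} to a lattice to obtain independence between different directions. Invariance under the whole group $G$ then identifies the limit.

Let $\LL$ be the space of $1$-Lipschitz functions on $\XX$, with the metric
\[
\sup_z|f(z)-f'(z)|\,e^{-d(o,z)}.
\]
This metric induces locally uniform convergence, and its closed bounded sets are compact. We shall use the following fact \cite[Theorem II.8.13]{bh}. If $z_n\to\infty$, then $d(\cdot,z_n)-d(o,z_n)$ converges if and only if the direction of $z_n$ at $o$ converges. The limit is the Busemann function of the limiting direction.

\begin{proof}[Proof of Theorem~\ref{thm:sym}]
By the theorems of Borel and Selberg, $G$ contains a torsion-free cocompact lattice $\Gamma$. It has sectors by Proposition~\ref{pro:sectors}. Cutting the Poisson process along the translates of a fundamental domain identifies the action of $\Gamma$ with a Bernoulli shift, in which $T^u$ replaces $\Pi_n$ by $u^{-1}\Pi_n$.

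Let $\Omega\subset\XX$ be a bounded fundamental domain, and let $p_n$ be the probability of $A^n=\{\Pi_n\cap\Omega\ne\emptyset\}$. Then $0<p_n\to0$. Choose $r_n$ so that
\begin{equation}\label{eq:quantile}
\PP(d(o,\Pi_n)>r_n)\le e^{-1}\le\PP(d(o,\Pi_n)\ge r_n).
\end{equation}

\emph{Step 1: subsequential limits.} A union bound gives $hr_n\ge(1-o(1))\log(1/p_n)$. Conversely, apply both statements of Theorem~\ref{thm:void} to $A^n$ with $hr=(1+\eta)\log(1/p_n)$, for any small $\eta>0$. Then $\Lambda\to\infty$, so $\PP(d(o,\Pi_n)\le r+C)\to1$. Therefore
\begin{equation}\label{eq:scale}
p_n=e^{-hr_n+o(r_n)}.
\end{equation}

A Bernoulli shift over a non-amenable group has a spectral gap (see \cite{ln}). That is, $\Var f\le C\sum_s\EE(f-f\circ T^s)^2$, where $s$ runs over a finite generating set. Applied to truncations of $d(o,\Pi_n)$, this gives $\Var d(o,\Pi_n)\le C$. Hence $d(o,\Pi_n)-r_n$ is tight.

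Consider the random closed subsets
\[
\Z_n=\{d(\cdot,z)-r_n\colon z\in\Pi_n\}\subset\LL.
\]
Their laws are $G$-invariant. The space of closed subsets of $\LL$ is compact for the Fell topology, so we may pass to a subsequence along which $\Z_n$ converges in distribution to some $\Z$. The law of $\Z$ is $G$-invariant. By tightness, almost surely $\Z$ is non-empty and $f(o)$ is bounded below on $\Z$. Also by tightness, $d(\cdot,\Pi_n)-r_n$ converges in distribution to $\min_{f\in\Z}f$.

Fix $\eta>0$ and $s\in\RR$. By \eqref{eq:regular}, \eqref{eq:scale} and a union bound over the translates of $\Omega$, with probability tending to one every $z\in\Pi_n\cap B(o,r_n+s)$ satisfies $|a(z)-r_n\hat\rho|\le\eta r_n$. Thus $\Z\subset\B\times\RR$ almost surely.

\emph{Step 2: independence.} Let $W_1,\dots,W_k\subset\B\times\RR$ be compact sets with disjoint projections on $\B$. We claim that
\begin{equation}\label{eq:product}
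\PP\Big(\Z\cap\bigcup_iW_i=\emptyset\Big)=\prod_i\PP(\Z\cap W_i=\emptyset).
\end{equation}
Let $W_i^\delta$ be the closed $\delta$-neighbourhood of $W_i$ in $\LL$. Cut $\Omega$ into finitely many cells of diameter at most $\delta$, and translate them by $\Gamma$ to tile $\XX$. Let $Y_n$ record which cells of $\Omega$ meet $\Pi_n$. Then $H(Y_n)\le C_\delta\,p_n\log(1/p_n)$. By \eqref{eq:scale}, the hypothesis of Theorem~\ref{thm:void} holds for $r=r_n+C$, for any fixed small $\epsilon$ and all large $n$.

Let $U_i^n$ be the union of the cells containing a point $z$ with $d(\cdot,z)-r_n\in W_i^\delta$. Then
\begin{equation}\label{eq:sandwich}
\{\Z_n\cap W_i^{2\delta}=\emptyset\}\subset\{\Pi_n\cap U_i^n=\emptyset\}\subset\{\Z_n\cap W_i^\delta=\emptyset\}.
\end{equation}
The points of $U_i^n$ are at distance $r_n+O(1)$ from $o$. For small $\delta$ and large $n$, the fact recalled above shows that points of $U_i^n$ and $U_j^n$, $i\ne j$, make an angle at $o$ that is bounded below. By non-positive curvature they are at distance at least $cr_n$ from each other. Take $\epsilon<c/2$.

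For a union of cells $U$, use in Theorem~\ref{thm:void} the events
\[
A_u=\{\Pi_n\cap\Omega\cap u^{-1}U\ne\emptyset\}\subset A^n,
\]
which belong to $\sigma(Y_n)$. Call $\Lambda(U)$ the resulting parameter. The separation of the sets $U_i^n$ gives $\Lambda(\bigcup_iU_i^n)=\sum_i\Lambda(U_i^n)$. Hence
\[
\PP\Big(\Pi_n\cap\bigcup_iU_i^n=\emptyset\Big)=\prod_i\PP(\Pi_n\cap U_i^n=\emptyset)+o(1).
\]
In the Fell topology, missing a compact set is an open condition and missing an open set is a closed condition. Using \eqref{eq:sandwich}, we let $n\to\infty$ and then $\delta\to0$ to obtain \eqref{eq:product}.

Since $\Z$ is bounded below, \eqref{eq:product} extends to sets $W_i=\{(\xi,t)\colon\xi\in S_i,\ t\le f(\xi)\}$, where the $S_i$ are disjoint compact sets and $f$ is continuous.

\emph{Step 3: identification.} Let $\Z^*$ consist of the lowest point of $\Z$ in each fibre $\{\xi\}\times\RR$ that $\Z$ meets. The group $G$ permutes the fibres and preserves their order. So the mean measure of $\Z^*$ is $G$-invariant.

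Choose $t_0$ such that $\Z$ misses $\B\times(-\infty,t_0]$ with probability $\beta>0$. For disjoint compact sets $S_i\subset\B$, \eqref{eq:product} gives
\[
\sum_i\PP\big(\Z\text{ meets }S_i\times(-\infty,t_0]\big)\le-\log\beta.
\]
The manifold $\B$ can be covered by a bounded number of such families, with arbitrarily small diameters. By Fatou's lemma, the mean measure of $\Z^*$ is finite on $\B\times(-\infty,t_0]$. As $G$ acts transitively on $\B\times\RR$, this measure is locally finite. It therefore equals $\theta\nu$ for some $\theta\in(0,\infty)$.

Let $f$ be continuous on $\B$ and put $W_f=\{(\xi,t)\colon t\le f(\xi)\}$. Take finite families of disjoint compact sets $S_i$ whose diameters tend to $0$ and whose total $\sigma$-measure tends to $1$. Let $\pi_i$ be the probability that $\Z^*$ has a point of $W_f$ above $S_i$. Then $\max_i\pi_i\to0$. The number of points of $\Z^*\cap W_f$ is integrable and these points lie in distinct fibres, so $\sum_i\pi_i\to\theta\nu(W_f)$ by dominated convergence. By \eqref{eq:product},
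\[
\PP(\Z\cap W_f=\emptyset)=\lim\prod_i(1-\pi_i)=e^{-\theta\nu(W_f)}.
\]

Given finitely many points $z_j\in\XX$ and numbers $s_j$, take $f(\xi)=\max_j(s_j-b_\xi(z_j))$. The event $\Z\cap W_f=\emptyset$ says exactly that the minimum of $\Z$ exceeds $s_j$ at each $z_j$. So this minimum has the same law as the minimum of a Poisson process of intensity $\theta\nu$. In particular its value at $o$ exceeds $s$ with probability $\exp(-\theta e^{hs})$, and \eqref{eq:quantile} forces $\theta=1$.

The limit does not depend on the subsequence, which proves the second statement of the theorem. The first follows from it, because \eqref{eq:vol} gives $\vol B(o,r_n+s)/\vol B(o,r_n)\to e^{hs}$.
\end{proof}

\end{document}
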